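# Gerchberg–Saxton converges from almost every starting point at the optimal sampling rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the unmodified Gerchberg–Saxton algorithm recovers every signal in $\mathbb C^n$, from almost every starting point, given $O(n)$ complex Gaussian measurements. This proves a 2016 conjecture of Waldspurger in a stronger form. The same holds for $O(\log n)$ coded diffraction patterns with Gaussian or suitable finite-alphabet masks, and for a random convolution of length $O(n\log n)$. In all three models the plain amplitude least-squares loss has no spurious local minimizers, with no smoothing or overparametrization. The results hold for all signals simultaneously and are stable under noise. A clipped version of the algorithm, started at random, needs only logarithmically many iterations.

## 1. Introduction

Let $A\in\mathbb C^{m\times n}$, $n\ge2$, have rows $a_k^*$. Phase retrieval asks for $x\in\mathbb C^n$, up to a global phase, given $b\approx|Ax|$. Write
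$$\langle u,v\rangle=u^*v,\qquad \|v\|_m=\|v\|/\sqrt m,\qquad \operatorname{dist}(z,x)=\min_\theta\|z-e^{i\theta}x\|.$$
Put $\operatorname{ph}(y)=y/|y|$ and $\operatorname{ph}(0)=1$. The oldest method, alternating projections or Gerchberg–Saxton (GS) [10], iterates
$$z_{t+1}=Tz_t,\qquad Tz=A^\dagger\big(b\odot\operatorname{ph}(Az)\big).$$
It is a descent method for the nonsmooth amplitude loss
$$f(z)=\tfrac12\big\|\,|Az|-b\,\big\|_m^2 .$$

### 1.1 Previous results

**Gerchberg–Saxton.** For complex Gaussian $A$, Waldspurger [22] proved convergence for $m\ge Cn$ after spectral initialization, and for $m\ge Cn^2$ without it. She conjectured that for each $\epsilon>0$ there is $C$ such that, for $m\ge Cn$, a random isotropic start succeeds with probability at least $1-\epsilon$ [22, Conjecture 4.1]. The best result we know is due to Zhang [23] and needs $m/\log^3m\ge Cn^{3/2}\log^{1/2}n$. For real Gaussian measurements, random initialization has been justified for other algorithms, including gradient descent with $n\operatorname{polylog}n$ samples [8] and approximate message passing with $O(n)$ samples [9].

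**Gaussian landscapes.** The quartic intensity loss has no spurious local minimizers for $m\gtrsim n\log^3n$ [20], later improved to $m\gtrsim n\log n$ [5]. The order $m\asymp n$ was reached by redesigning the loss [15, 4], for instance by the quotient models of Cai, Huang, Li and Wang [3]. McRae [17] treated the unsmoothed amplitude loss with overparametrization, and left open whether overparametrization is necessary.

**Structured measurements.** For coded diffraction patterns [7] and a fixed signal, $O(\log n)$ masks suffice for a two-stage method [14] and for PhaseLift [11]. A guarantee for all signals simultaneously is listed as open in [11]. The only global landscape theorem we know is by Cai, Jin, Wu and Xia [6]. It concerns a fixed signal and optimizes over $n\times r$ matrices with $r\asymp\log^5n$. For random convolutions, the guarantee of [18] uses spectral initialization and a sample size that depends on the spectrum of the signal.

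### 1.2 New results

Everything follows from one deterministic condition. A standard complex Gaussian has $\mathbb E|g|^2=1$.

**Definition.** For $0<\varepsilon\le1/4$, the matrix $A$ is *$\varepsilon$-Gaussian* if
$$\|A^*A/m-I\|\le\varepsilon,\tag{G1}$$
$$\Big|\frac1m\sum_{k=1}^m e^{i\operatorname{Re}(Az)_k}-e^{-\|z\|^2/4}\Big|\le\varepsilon\quad\text{whenever }\|z\|\le1/\varepsilon.\tag{G2}$$

For $0<\tau\le 1/2$, define the clipped iteration by
$$\chi_\tau(y,\beta)=\min(\beta,|y|/\tau)\operatorname{ph}(y),\qquad T_\tau z=A^\dagger\chi_\tau(Az,b),$$
where $\chi_\tau$ acts entrywise. This is the kind of smoothing used in [4]. Put $\chi_0(y,\beta)=\beta\operatorname{ph}(y)$, so that $T_0=T$.

**Theorem 1.** There are absolute constants $\varepsilon_0,\tau,C>0$ with the following property. Let $A$ be $\varepsilon_0$-Gaussian. Let $x\ne0$ and $b\in[0,\infty)^m$ be arbitrary subject to $\nu:=\|b-|Ax|\|_m\le\varepsilon_0\|x\|$.

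**(a) Global convergence.** For Lebesgue-almost every $z_0$, the GS iterates converge, and there is a finite $t_0$ such that
$$\operatorname{dist}(z_t,x)\le(3/4)^{t-t_0}\|x\|+8\nu\qquad(t\ge t_0).$$

**(b) Landscape.** If $\operatorname{dist}(z,x)>8\nu$, then either $f$ has a negative one-sided directional derivative at $z$, or $f$ is smooth near $z$ and its Hessian at $z$ has an eigenvalue at most $-1/4$. In particular, for $\nu=0$ the only local minimizers are the points $e^{i\theta}x$.

**(c) Logarithmic time.** Let $z_0$ be uniform on the sphere of radius $\frac\pi4\|b\|_m$, and let $z_{t+1}=T_\tau z_t$. For each $\zeta\in(0,1)$, with probability at least $1-\zeta$,
$$\operatorname{dist}(z_t,x)\le C\sqrt{n/\zeta}\,(3/4)^t\|x\|+8\nu\qquad(t\ge0).$$

**Theorem 2.** For every $\varepsilon\in(0,1/4]$ there are $C,c>0$ such that $A$ is $\varepsilon$-Gaussian with the stated probability in each of the following models.

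1. **Gaussian.** The entries of $A$ are independent standard complex Gaussians and $m\ge Cn$. The probability is at least $1-e^{-cm}$.
2. **Coded diffraction.** $Az=(FD_1z,\dots,FD_Lz)$ with $L\ge C\log n$. Here $F$ is any matrix with unimodular entries and orthogonal columns, such as a possibly oversampled discrete Fourier transform in any dimension. The diagonal masks $D_\ell$ have independent standard complex Gaussian entries. The probability is at least $1-e^{-cL}$. The Gaussian law may be replaced by a symmetric finitely supported law, depending only on $\varepsilon$, that satisfies the usual conditions $\mathbb Ed^2=0$, $\mathbb E|d|^2=1$, $\mathbb E|d|^4=2$ of [6, 7].
3. **Convolution.** $Az$ is the cyclic convolution of the zero-padded vector $z$ with a standard complex Gaussian vector of length $m\ge Cn\log n$. The probability is at least $1-e^{-cm/n}$.

Since $T(\lambda z)=Tz$ for $\lambda>0$, part (a) holds almost surely for any nonzero isotropic random start. **This proves Waldspurger's conjecture**, with a constant independent of $\epsilon$ and an exponentially small failure probability. Part (b) answers McRae's question for complex Gaussian measurements. It also gives, to our knowledge, the first benign landscape for coded diffraction patterns without overparametrization.

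**Optimality.** The order $m\asymp n$ is clearly necessary. So is $L\asymp\log n$, whatever the masks, if (G1) and (b) are to hold. Indeed, apply (b) with $x=e_j$ and $b=|Ae_{j'}|$, for which $e_{j'}$ is a global minimizer. It shows that the $n$ vectors $L^{-1/2}(|(D_\ell)_{jj}|)_{\ell\le L}$ are pairwise separated by an absolute constant. By (G1) they lie in the ball of radius 2 in $\mathbb R^L$, so $n\le C^L$.

**Scope.** We do not bound $t_0$ in (a); the iteration bound (c) is for the clipped map. The constants come from compactness arguments and are not computed. We do not cover every mask law allowed in [6, 7], and in particular not octanary masks. Section 7 shows that (b) fails for pure phase masks.

**Method.** The singularities of $f$ all have the concave sign. Fatou's lemma therefore gives negative curvature without any concentration of the Hessian (Section 3). On the sphere, GS is injective and expands volume near its singularities, so almost no orbit can converge to one (Section 4). For structured measurements, we reveal a worst-case vector one coordinate at a time, largest first, and couple the masks to fresh Gaussians (Section 6).

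## 2. Basic estimates

By scaling, assume $\|x\|=1$ in Sections 2–5. Call $(A,x,b)$ an *$\varepsilon$-instance* if $A$ is $\varepsilon$-Gaussian and $\nu\le\varepsilon$. Derivatives refer to the real inner product $\operatorname{Re}\langle\cdot,\cdot\rangle$. We have
$$f(z)=\tfrac12\|Az\|_m^2-\Phi(z)+\tfrac12\|b\|_m^2,\qquad \Phi(z)=\frac1m\sum_k b_k|a_k^*z|.$$
Let $\mathcal I=\{k:b_k>0,\ a_k\ne0\}$. Call $z$ *regular* if $a_k^*z\neq0$ for all $k\in\mathcal I$. Near a regular point $f$ is smooth, $\nabla f(z)=\frac1mA^*A(z-Tz)$, and
$$Q_z(h):=\nabla^2\Phi(z)[h,h]=\frac1m\sum_{k\in\mathcal I}\frac{b_k}{|a_k^*z|^3}\Big(\operatorname{Im}\big(\overline{a_k^*z}\;a_k^*h\big)\Big)^2.\tag{1}$$

### 2.1 The population map

Write $z_\parallel=xx^*z$, $z_\perp=z-z_\parallel$ and $s=\|z_\parallel\|^2/\|z\|^2$. For a standard complex Gaussian vector $a$, the classical formula for correlated Rayleigh variables reads
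$$\mathbb E|a^*x||a^*z|=\|z\|\varphi(s),\qquad \varphi(s)=\frac\pi4\sum_{k\ge0}\binom{1/2}{k}^2s^k .$$
It follows from the Laguerre expansion $\sqrt t=\frac{\sqrt\pi}2\sum_k(-1)^k\binom{1/2}kL_k(t)$ and the identity $\mathbb E L_j(|a^*x|^2)L_k(|a^*z|^2)=\delta_{jk}s^k$ for unit $z$.

The coefficients of $\varphi$ are $O(k^{-3})$, so $\varphi\in C^1[0,1]$. Taking gradients gives, for $z\ne0$,
$$\bar Tz:=\mathbb E\big[a\,|a^*x|\operatorname{ph}(a^*z)\big]=\frac{p(s)z_\parallel+q(s)z_\perp}{\|z\|},\qquad q=\varphi-2s\varphi',\quad p=q+2\varphi'.\tag{2}$$
For $k\geq1$ we have $(2k-1)|\binom{1/2}k|=4^{-k}\binom{2k}k\le\frac12$, and $\sum_{k\ge1}|\binom{1/2}k|=1$. Hence $\pi/8\le q\le\pi/4$. Also $2\varphi'\ge\pi/8$. Therefore
$$p\ge\tfrac32q>0,\qquad p(0)=\tfrac{3\pi}8,\quad q(0)=\tfrac\pi4,\quad p(1)=1,\qquad \tfrac\pi4\le\|\bar Tz\|\le1.\tag{3}$$
The last bounds follow from $\langle z,\bar Tz\rangle=\|z\|\varphi(s)$ and from Cauchy–Schwarz.

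By (2) and (3), the fixed points of $\bar T$ are exactly the points $e^{i\theta}x$ and the points of the *equator*
$$\mathcal E=\{w: w_\parallel=0,\ \|w\|=\pi/4\}.$$

### 2.2 A limit principle

**Lemma 3.** Consider $\varepsilon_j$-instances $(A_j,x_j,b_j)$ of arbitrary dimensions with $\varepsilon_j\to0$. For a fixed $l$, let $v_j^1,\dots,v_j^l$ be vectors of bounded norm. Along a subsequence the following hold.

The Gram matrices of $(x_j,v_j^1,\dots,v_j^l)$ converge to that of some vectors $(x,v^1,\dots,v^l)$ in $\mathbb C^{l+1}$. On a common probability space there are random vectors $(B_j,X_j,V_j^1,\dots,V_j^l)$, distributed as a uniformly chosen row of $(b_j,A_jx_j,A_jv_j^1,\dots,A_jv_j^l)$, which converge almost surely and in $L^2$ to $(|X|,X,V^1,\dots,V^l)$. The vector $(X,V^1,\dots,V^l)$ has the law of $(a^*x,a^*v^1,\dots,a^*v^l)$.

*Proof.* Choose a subsequence along which the Gram matrices converge. Applied to each fixed complex linear combination of the vectors, (G2) gives convergence of the joint characteristic functions. Since $\mathbb E(B_j-|X_j|)^2\to0$, the full vectors converge in law. Skorokhod's representation makes the convergence almost sure. By (G1) the second moments converge, so it also holds in $L^2$. ∎

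In particular, expectations pass to the limit for any almost surely convergent expression bounded by a constant times the squared norm of these vectors. We write $Y_j,H_j,V_j$ for the variables belonging to vectors $z_j,h_j,v_j$.

**Lemma 4.**

(i) For every $\delta>0$, if $\varepsilon$ and $\tau\ge0$ are small enough, every $\varepsilon$-instance satisfies $\|T_\tau z-\bar Tz\|\le\delta$ on $\mathcal R=\{\frac12\le\|z\|\le2\}$. For $\tau=0$ this holds for all $z\ne0$.

Moreover, there are absolute constants $r_0\in(0,1]$ and $c_0>0$ such that every $\varepsilon$-instance with $\varepsilon$ small enough satisfies the following.

(ii) If $0\le\tau\le\frac12$ and $\operatorname{dist}(z,x)\le r_0$, then $\operatorname{dist}(T_\tau z,x)\le\frac34\operatorname{dist}(z,x)+2\nu$.

(iii) For every regular $z$ and every $h$,
$$Q_z(h)\ge \frac{c_0}{\|z\|}\,\min_{\lambda\in\mathbb R}\|h-\lambda z\|^2.\tag{4}$$

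Part (ii) is a uniform and noisy version of Waldspurger's local contraction theorem [22].

*Proof.* (i) Take any sequences with $\varepsilon_j,\tau_j\to0$, $z_j\in\mathcal R$ and $\|v_j\|=1$. By (G1) and Lemma 3, along a subsequence,
$$\langle v_j,T_{\tau_j}z_j\rangle=\mathbb E\big[\bar V_j\chi_{\tau_j}(Y_j,B_j)\big]+o(1)\longrightarrow\mathbb E\big[\bar V|X|\operatorname{ph}(Y)\big]=\langle v,\bar Tz\rangle,$$
because $Y\ne0$ almost surely. By (2), $\langle v_j,\bar Tz_j\rangle$ is a continuous function of the Gram matrix, so it has the same limit. Thus no sequence of counterexamples exists. The last statement follows by homogeneity.

(ii) Multiplying $x$ by a phase, write $z=x+\sigma h$ with $\sigma=\operatorname{dist}(z,x)$, $\|h\|=1$ and $\langle x,h\rangle$ real. The function $\chi_\tau$ is 1-Lipschitz in $\beta$, so
$$\|T_\tau z-x\|\le(1-\varepsilon)^{-1/2}\big(\|\chi_\tau(Az,|Ax|)-Ax\|_m+\nu\big).$$
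It suffices to bound the first norm on the right by $0.72\,\sigma$ when $\varepsilon$ and $\sigma$ are small. This is trivial for $\sigma=0$. Otherwise take sequences with $\varepsilon_j,\sigma_j\to0$, apply Lemma 3, and put
$$W_j=\big(\chi_{\tau_j}(X_j+\sigma_jH_j,|X_j|)-X_j\big)/\sigma_j .$$
Since $|\chi_\tau(y,\beta)-y|\le\big||y|-\beta\big|$, we have $|W_j|\le2|H_j|$. Almost surely $X\neq0$, so the clipping is eventually inactive and $|W_j|\to|\operatorname{Im}(\overline{\operatorname{ph}X}\,H)|$. Now $H$ is the sum of $\langle x,h\rangle X$ and an independent complex Gaussian. Hence
$$\mathbb E|W_j|^2\to\tfrac12\big(1-\langle x,h\rangle^2\big)<0.72^2 .$$

(iii) The form $Q_z$ is homogeneous of degree $-1$ in $z$ and is unchanged by adding a real multiple of $z$ to $h$. So we may assume $\|z\|=\|h\|=1$ and $\operatorname{Re}\langle z,h\rangle=0$. Suppose $Q_{z_j}(h_j)\to0$ along instances with $\varepsilon_j\to0$. Lemma 3 and Fatou's lemma give
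$$\mathbb E\big[|X||Y|^{-3}(\operatorname{Im}\bar YH)^2\big]=0 .$$
Then $H/Y$ is almost surely real, which forces $h\in\mathbb Rz$. This contradicts the normalization. ∎

We always take $8\varepsilon_0<r_0$. Iterating (ii) then gives
$$\operatorname{dist}(z,x)\le r_0\quad\Longrightarrow\quad\operatorname{dist}(T_\tau^tz,x)\le(3/4)^t+8\nu\quad(t\ge0).\tag{5}$$

## 3. The landscape: proof of Theorem 1(b)

Suppose $z$ is not regular, say $a_k^*z=0$ with $k\in\mathcal I$. Every summand of $\Phi$ is convex, so
$$f'(z;a_k)+f'(z;-a_k)\le-\tfrac2m b_k\|a_k\|^2<0 .$$
One of these directional derivatives is therefore negative. A regular point with nonzero gradient also has a negative directional derivative.

It remains to treat regular $z$ with $Tz=z$ and $\operatorname{dist}(z,x)>8\nu$. By Lemma 4(ii), such a point has $\operatorname{dist}(z,x)>r_0$. We claim that, for $\varepsilon$ small,
$$\nabla^2f(z)[x,x]+\nabla^2f(z)[ix,ix]\le-\tfrac12,\tag{6}$$
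which proves (b).

If not, take counterexamples $z_j$ with $\varepsilon_j\to0$. Lemma 4(i) gives $\|z_j-\bar Tz_j\|\to0$. By (3) the $z_j$ are bounded and bounded away from zero. The limit $z$ given by Lemma 3 is a fixed point of $\bar T$ with $\operatorname{dist}(z,x)\ge r_0$, so $z\in\mathcal E$. Hence $X$ and $4Y/\pi$ are independent standard complex Gaussians. By (1) and Fatou's lemma,
$$\liminf_j\big(Q_{z_j}(x_j)+Q_{z_j}(ix_j)\big)=\liminf_j\mathbb E\frac{B_j|X_j|^2\mathbf 1_{Y_j\ne0}}{|Y_j|}\ge\mathbb E|X|^3\,\mathbb E\frac1{|Y|}=\frac{3\sqrt\pi}4\cdot\frac4{\sqrt\pi}=3 .$$
Since $2\|A_jx_j\|_m^2\to2$, the left side of (6) has limit superior at most $-1$. This is a contradiction. ∎

## 4. Almost every orbit: proof of Theorem 1(a)

The usual saddle-avoidance theorem [13] needs a Lipschitz gradient and a small step size. The map $T$ is discontinuous, and an orbit might converge to a discontinuity. The next deterministic result deals with this.

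**Proposition 5.** Let $A$ be injective, let $b\ge0$ with $\mathcal I\neq\emptyset$, and suppose (4) holds for some $c_0>0$. For almost every $z_0$, the GS iterates converge to a regular point at which $\nabla f=0$ and $\nabla^2f\succeq0$.

*Proof.* The hypothesis (with a different $c_0$) and the conclusion are invariant under invertible complex linear changes of variable. So assume $A^*A=mI$. At regular points we then have $Tz=\nabla\Phi(z)=z-\nabla f(z)$ and $\|Tz\|\le\|b\|_m$. Also
$$\operatorname{Re}\langle Tz,v\rangle\le\Phi(v)\ \text{ for all }v,\qquad\operatorname{Re}\langle Tz,z\rangle=\Phi(z).\tag{7}$$
If $\Phi(h)=0$, then $Q_z(h)=0$ for every regular $z$, and (4) gives $h=0$. So $\Phi\ge c_1>0$ on the unit sphere $\mathbb S$, and (7) gives $\|Tz\|\ge c_1$.

Let $\Omega\subset\mathbb S$ be the set of regular unit vectors. It is open and has full measure. Define the smooth map
$$S:\Omega\to\mathbb S,\qquad S(z)=Tz/\|Tz\| .$$
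The normalized GS iterates follow $S$ as long as they are regular.

*Step 1: $S$ is injective.* Suppose $Tz=\lambda Tz'$ with $z,z'\in\Omega$ and $\lambda>0$. By (7), $\Phi(z)=\lambda\operatorname{Re}\langle Tz',z\rangle\le\lambda\Phi(z)$, so $\lambda\ge1$. By symmetry $\lambda=1$. Thus $\operatorname{Re}\langle Tz,z'\rangle=\Phi(z')$. This forces $a_k^*z$ and $a_k^*z'$ to have the same phase for every $k\in\mathcal I$. Hence $Q_z(z')=0$, and (4) gives $z'=\pm z$. As the phases agree, $z'=z$.

*Step 2: $S$ expands volume near the singular set.* The symmetric operator $\nabla^2\Phi(z)$ annihilates $z$, so it preserves the tangent space $T_z\mathbb S$. By (4), its $2n-1$ eigenvalues on that space are at least $c_0$.

The derivative $DS(z)$ is this operator, followed by orthogonal projection onto $T_{S(z)}\mathbb S$ and division by $\|Tz\|$. The projection between the two tangent spaces has absolute determinant $\operatorname{Re}\langle z,S(z)\rangle=\Phi(z)/\|Tz\|$. Therefore
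$$|\det DS(z)|=\frac{\Phi(z)}{\|Tz\|^{2n}}\det\big(\nabla^2\Phi(z)|_{T_z\mathbb S}\big)\ge c_2\operatorname{tr}\nabla^2\Phi(z)=\frac{c_2}m\sum_{k\in\mathcal I}\frac{b_k\|a_k\|^2}{|a_k^*z|},\tag{8}$$
where $c_2>0$ depends on $A$ and $b$ but not on $z$.

In particular $S$ is a diffeomorphism onto its image, and preimages of null sets are null. So almost every orbit stays in $\Omega$ forever. We consider only such orbits from now on.

*Step 3: these orbits converge.* This is the standard Łojasiewicz argument [1]. From (7),
$$f(z_t)-f(z_{t+1})\ge\tfrac12\|z_{t+1}-z_t\|^2=\tfrac12\|\nabla f(z_t)\|^2 .$$
So $\nabla f(z_t)\to0$. Let $z_*$ be a cluster point of the bounded sequence $(z_t)$. It is a critical point of $f$ in the sense of the limiting subdifferential.

The function $f$ is continuous and semialgebraic. By the nonsmooth Łojasiewicz inequality [2, Theorem 3.1], there are $\theta\in(0,1)$, $C_*$ and a ball $U$ around $z_*$ such that $|f(z)-f(z_*)|^\theta\le C_*\|\nabla f(z)\|$ at all regular $z\in U$.

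Put $e_t=f(z_t)-f(z_*)$, which decreases to $0$. If some $e_t$ vanishes, the orbit is eventually constant. Otherwise, whenever $z_t\in U$, concavity gives
$$e_t^{1-\theta}-e_{t+1}^{1-\theta}\ge(1-\theta)e_t^{-\theta}(e_t-e_{t+1})\ge\frac{1-\theta}{2C_*}\|z_{t+1}-z_t\| .$$
Sum this from a time at which $\|z_t-z_*\|$ and $e_t$ are sufficiently small. The orbit then stays in $U$ and has finite length. Hence $z_t\to z_*$, and $\|z_*\|\ge c_1$.

*Step 4: almost no orbit has a nonregular limit.* Let $\Lambda$ be the Borel set of points whose whole forward orbit lies in $\{z\in\Omega:|\det DS(z)|\ge2\}$. Then $S(\Lambda)\subset\Lambda$. By injectivity,
$$\operatorname{vol}\Lambda\ge\operatorname{vol}S(\Lambda)=\int_\Lambda|\det DS|\ge2\operatorname{vol}\Lambda .$$
So $\Lambda$ is null. By (8), a normalized orbit with a nonregular limit eventually enters $\Lambda$. Its starting point thus lies in the null set $\bigcup_tS^{-t}\Lambda$.

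*Step 5: almost no orbit converges to a regular strict saddle.* A regular limit $z_*$ satisfies $Tz_*=z_*$. So $u=z_*/\|z_*\|$ is fixed by $S$, and $DS(u)=\nabla^2\Phi(z_*)|_{T_u\mathbb S}$. If $\nabla^2f(z_*)=I-\nabla^2\Phi(z_*)$ has a negative eigenvalue, then $DS(u)$ has an eigenvalue greater than 1.

Now argue as in [13]. Since $S$ is a local diffeomorphism, the center-stable manifold theorem [19, Theorem III.7] applies. It gives a neighborhood $U_u$ of $u$ such that all points whose forward orbits stay in $U_u$ lie in a $C^1$ submanifold of positive codimension. Countably many $U_u$ cover the set of all such fixed points. An orbit converging to one of them eventually stays in one of these countably many neighborhoods. By Step 2, the starting points of such orbits form a null set. ∎

By Lemma 4(iii), Proposition 5 applies. By Theorem 1(b), the limit is within distance $8\nu<r_0$ of $x$. So some iterate is within distance $r_0$, and (5) proves Theorem 1(a). ∎

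## 5. Logarithmic time: proof of Theorem 1(c)

For $w\in\mathcal E$ put $\hat w=w/\|w\|$. Differentiating (2) gives
$$J_wh:=D\bar T(w)h=\tfrac32h_\parallel+\big(h_\perp-\operatorname{Re}\langle\hat w,h\rangle\,\hat w\big).\tag{9}$$
So $J_w$ multiplies the parallel component by $3/2$ and does not expand the perpendicular one.

**Lemma 6.** There are absolute constants $\rho\in(0,\frac14]$ and $\tau_1\in(0,\frac12]$ with the following property. If $0<\tau\le\tau_1$ and $\varepsilon$ is small enough depending on $\tau$, then for every $\varepsilon$-instance, every $w\in\mathcal E$, and all $z,z'$ within distance $\rho$ of $w$,
$$\|T_\tau z-T_\tau z'-J_w(z-z')\|\le\tfrac1{10}\|z-z'\| .$$

*Proof.* For $y,h,v\in\mathbb C$ and $\beta\geq0$ define
$$K_\tau(y,\beta;h,v)=\begin{cases}\tau^{-1}\operatorname{Re}(\bar vh),&|y|<\tau\beta,\\ \beta|y|^{-3}\operatorname{Im}(\bar yh)\operatorname{Im}(\bar yv),&|y|\ge\tau\beta,\ y\ne0,\end{cases}$$
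and $K_\tau=0$ otherwise. Off the circle $|y|=\tau\beta$, this is the derivative of $\operatorname{Re}(\bar v\chi_\tau(y,\beta))$ with respect to $y$ in direction $h$. It satisfies $|K_\tau|\le\min(1/\tau,\beta/|y|)|h||v|$.

For unit vectors $h,v$ and $z\in\mathcal R$, let
$$\bar K_\tau(z;h,v)=\mathbb EK_\tau(a^*z,|a^*x|;a^*h,a^*v).$$
A complex Gaussian has finite negative moments of all orders below 2. By Hölder's inequality the integrands are therefore bounded in $L^{3/2}$, uniformly in $\tau,z,h,v$. This uniform integrability shows that $\bar K_\tau$ is jointly continuous in all its arguments at $\tau=0$. It also justifies differentiating (2) under the expectation, so $\bar K_0(w;h,v)=\operatorname{Re}\langle v,J_wh\rangle$.

Only five vectors are involved, so we may work in $\mathbb C^5$. Compactness then gives absolute $\rho$ and $\tau_1$ such that
$$|\bar K_\tau(z;h,v)-\operatorname{Re}\langle v,J_wh\rangle|\le\tfrac1{20}\qquad(\tau\le\tau_1,\ \|z-w\|\le\rho).$$

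Now fix $\tau\in(0,\tau_1]$. Such a $z$ is not parallel to $x$, so $|a^*z|\ne\tau|a^*x|$ almost surely. By Lemma 3 and the bound $|K_\tau|\le|h||v|/\tau$, for small $\varepsilon$ we have, uniformly,
$$\Big|\frac1m\sum_kK_\tau(a_k^*z,b_k;a_k^*h,a_k^*v)-\operatorname{Re}\langle v,J_wh\rangle\Big|\le\tfrac1{15}.$$
Integrate along the segment from $z'$ to $z$, noting that a nonconstant segment in $\mathbb C$ meets a circle at most twice. This proves the claim, with constant $1/15$, for the map $z\mapsto\frac1mA^*\chi_\tau(Az,b)$. Multiplying by $(A^*A/m)^{-1}=I+O(\varepsilon)$ finishes the proof. ∎

**Choice of constants.** By (2) and (3), choose $\eta\in(0,\rho/8]$ such that $\bar Tz$ is within $\rho/4$ of $\mathcal E$ for all $z$ in the band
$$\mathcal B=\{z\in\mathcal R:\|z_\parallel\|\le\eta\}.$$
The map $\bar T$ multiplies $\|z_\perp\|/\|z_\parallel\|$ by at most $2/3$, and $p(1)=1$. So there is an absolute $k_0$ with $\operatorname{dist}(\bar T^{k_0}z,x)\le r_0/2$ on $\mathcal R\setminus\mathcal B$.

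By (2), $\bar T$ has a dimension-free modulus of continuity on $\mathcal R$. Using Lemma 4(i), fix $\tau$ and then $\varepsilon_0$ so small that Lemma 6 applies and the following hold:

- $T_\tau\mathcal R\subset\mathcal R$, and $T_\tau\mathcal B$ lies within $\rho/2$ of $\mathcal E$;
- $\operatorname{dist}(T_\tau^{k_0}z,x)\le r_0$ for all $z\in\mathcal R\setminus\mathcal B$;
- the initial radius $R_0=\frac\pi4\|b\|_m$ is within $\rho/4$ of $\pi/4$.

**Leaving the band.** We compare two orbits, an idea used for saddle escape in [12]. Write
$$z_0=R_0\big(\alpha x+\sqrt{1-|\alpha|^2}\,u\big),\qquad u\perp x,\quad\|u\|=1,$$
and condition on $u$. The variable $\alpha$ has density $\frac{n-1}\pi(1-|\alpha|^2)^{n-2}\le n/\pi$ on the unit disc.

Suppose the orbits of $\alpha$ and $\alpha'$ both lie in $\mathcal B$ at times $0,\dots,t$. At each of these times, including time 0, both are within $\rho/2$ of $\mathcal E$. Let $\Delta_l$ be their difference at time $l$. Since $|\alpha|,|\alpha'|\le\frac12$, the cone condition
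$$\|(\Delta_l)_\perp\|\le\|(\Delta_l)_\parallel\|$$
holds at $l=0$.

If it holds at some $l<t$, then $\|\Delta_l\|\le2\sqrt2\,\eta\le\rho/2$. Both points are then within $\rho$ of a common $w\in\mathcal E$. Lemma 6 and (9) give
$$\|(\Delta_{l+1})_\parallel\|\ge\Big(\frac32-\frac{\sqrt2}{10}\Big)\|(\Delta_l)_\parallel\|,\qquad\|(\Delta_{l+1})_\perp\|\le\Big(1+\frac{\sqrt2}{10}\Big)\|(\Delta_l)_\parallel\| .$$
The first factor exceeds $4/3$ and the second is smaller than $4/3$. So the cone condition persists, and $2\eta\ge(4/3)^tR_0|\alpha-\alpha'|$.

The set of such $\alpha$ therefore has diameter at most $(3/4)^t$ and probability at most $n(3/4)^{2t}$. Let $t_1$ be the least integer making this bound at most $\zeta$, so that $(4/3)^{t_1}\le\frac43\sqrt{n/\zeta}$. With probability at least $1-\zeta$, the orbit comes within distance $r_0$ of $x$ by time $t_1+k_0$. After that (5) applies, and before that the distance is at most 3. This proves (c) with $C=4(4/3)^{k_0}$. ∎

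## 6. Random matrices: proof of Theorem 2

Constants in this section may depend on $\varepsilon$. Put $R=1/\varepsilon$. Under (G1), the left side of (G2) is 2-Lipschitz in $z$. It therefore suffices to bound it by $\varepsilon/2$ on an $\varepsilon/4$-net of the ball of radius $R$.

**Gaussian measurements.** Condition (G1) is the standard singular value estimate. At each point of a net of size $e^{Cn}$, Hoeffding's inequality bounds the failure probability by $4e^{-cm}$. A union bound proves part 1.

This union bound is useless for coded diffraction patterns, where a single sparse vector can fail with probability $e^{-O(L)}$. We replace it by a coupling.

### 6.1 A block model and the coupling lemma

Let $U_1,\dots,U_N\in\mathbb C^{m\times L}$ be deterministic matrices whose rows all have norm 1, and which satisfy $U_j^*U_{j'}=\frac mL\delta_{jj'}I$. Let $d_1,\dots,d_N$ be independent with the standard complex Gaussian law $\gamma$ on $\mathbb C^L$. Let $A$ have columns $U_jd_j$. Then
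$$\|Az\|_m^2=\frac1L\sum_j|z_j|^2\|d_j\|^2.\tag{10}$$
Coded diffraction is the case $N=n$ and $U_j=I_L\otimes Fe_j$, where $d_j$ lists the values of the $L$ masks at pixel $j$.

We use Talagrand's transport inequality [21] in the following form. If $\mu$ has density $\lambda$ with respect to $\gamma$, the Knothe–Rosenblatt map $\Psi$ pushes $\mu$ forward to $\gamma$ and satisfies
$$\int\|g-\Psi(g)\|^2\,d\mu(g)\le\int\log\lambda\,d\mu.\tag{11}$$
The constant is 1 because each real coordinate has variance $1/2$. The map consists of successive conditional quantile transforms, so it depends measurably on any parameters of $\mu$.

Sequential couplings of this kind go back to Marton [16]. Here the order of the coordinates depends on the data.

**Lemma 7.** Let $Z\in\mathbb C^N$ be any measurable function of $(d_1,\dots,d_N)$ with $\|Z\|\le R$, whose coordinates lie in a fixed set of $M$ complex numbers. There is a random vector $Y'\in\mathbb C^m$ such that
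$$\mathbb E\|AZ-Y'\|_m^2\le\frac{R^2\log(N^2M)}L,\qquad\mathbb E\exp\Big(i\operatorname{Re}Y'_k+\frac{\|Z\|^2}4\Big)=1\quad\text{for every }k .$$

*Proof.* Order the indices as $\pi_1,\dots,\pi_N$ so that the weights $w_r=|Z_{\pi_r}|^2$ are nonincreasing, breaking ties by index. Put $\xi_r=(\pi_r,Z_{\pi_r})$ and $g_r=d_{\pi_r}$. We reveal $\xi_1,g_1,\xi_2,g_2,\dots$ in this order. Let $\mathcal H_r$ be the $\sigma$-field generated by everything revealed before $g_r$. In particular $w_r$ is $\mathcal H_r$-measurable.

*Entropy bound.* Fix possible values of $\xi_1,\dots,\xi_l$, with distinct indices $j_1,\dots,j_l$. For any Borel set $E$,
$$\mathbb P\big(\xi_1,\dots,\xi_l\text{ take these values and }(g_1,\dots,g_l)\in E\big)\le\mathbb P\big((d_{j_1},\dots,d_{j_l})\in E\big)=\gamma^{\otimes l}(E).$$
So $(\xi_1,g_1,\dots,\xi_l,g_l)$ has density at most 1 with respect to the product of counting measures and copies of $\gamma$.

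Let $P_r$ be the conditional probability of the observed value of $\xi_r$, given everything revealed before it. Let $\lambda_r$ be the conditional density of $g_r$ given $\mathcal H_r$, with respect to $\gamma$, evaluated at $g_r$. Factoring the joint density gives, almost surely,
$$\sum_{r\le l}\log(P_r\lambda_r)\le0\qquad(1\le l\le N).\tag{12}$$
Each $\xi_r$ has at most $NM$ possible values, so $\mathbb E[1/P_r]\le NM$. The negative part of $\log\lambda_r$ is integrable because $t\log t\ge-1/e$. By (12), so is its positive part.

Multiply (12) by $w_l-w_{l+1}\ge0$, where $w_{N+1}=0$, and sum over $l$. This gives
$$\sum_rw_r\log\lambda_r\le\sum_rw_r\log\frac1{P_r}\le R^2\log\sum_r\frac1{P_r}.$$
By Jensen's inequality,
$$\mathbb E\sum_rw_r\log\lambda_r\le R^2\log(N^2M).\tag{13}$$

*Coupling.* Apply (11) to the conditional law of $g_r$ given $\mathcal H_r$. We obtain $g_r'$, a function of $g_r$ and the earlier data, whose conditional law given $\mathcal H_r$ is $\gamma$, and which satisfies
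$$\mathbb E\big[\|g_r-g_r'\|^2\mid\mathcal H_r\big]\le\mathbb E[\log\lambda_r\mid\mathcal H_r].$$
Put $Y'=\sum_rZ_{\pi_r}U_{\pi_r}g_r'$. As in (10),
$$\|AZ-Y'\|_m^2=\frac1L\sum_rw_r\|g_r-g_r'\|^2 .$$
The first assertion now follows from (13).

Given $\mathcal H_r$, the $r$-th summand $y_r$ of $Y_k'$ is a centered complex Gaussian of variance $w_r$, because the rows of $U_{\pi_r}$ have norm 1. So the bounded variable $\exp(i\operatorname{Re}y_r+w_r/4)$ has conditional mean 1. The earlier factors of this form are $\mathcal H_r$-measurable. Their product over all $r$ therefore has mean 1, which is the second assertion. ∎

**Proposition 8.** If $N\ge2$ and $L\ge C\log N$, the block model is $\varepsilon$-Gaussian with probability at least $1-e^{-cL}$.

*Proof.* Condition (G1) follows from (10), Bernstein's inequality and a union bound over $j$.

Let $\mathcal N$ be the set of vectors of norm at most $R$ with coordinates in $\frac{\varepsilon}{8\sqrt N}(\mathbb Z+i\mathbb Z)$. Rounding toward zero shows that it is an $\varepsilon/4$-net of the ball. Its coordinates take $M\le CN$ values. For $\omega\in\{\pm1,\pm i\}$ put
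$$\Gamma_\omega=\max_{z\in\mathcal N}\operatorname{Re}\Big[\omega\Big(e^{\|z\|^2/4}\,\frac1m\sum_ke^{i\operatorname{Re}(Az)_k}-1\Big)\Big].$$
Apply Lemma 7 to a maximizer $Z$. If $AZ$ is replaced by $Y'$, the bracket has mean zero. Hence
$$\mathbb E\Gamma_\omega\le e^{R^2/4}\,\mathbb E\|AZ-Y'\|_m\le Re^{R^2/4}\sqrt{\log(N^2M)/L}\le\varepsilon/8 .$$
By (10), $\Gamma_\omega$ is a Lipschitz function of $(d_1,\dots,d_N)$ with constant $Re^{R^2/4}/\sqrt L$. Gaussian concentration gives $\Gamma_\omega\le\varepsilon/4$ for all four $\omega$, except with probability $4e^{-cL}$. On this event the left side of (G2) is at most $\varepsilon/2$ on $\mathcal N$. Adjusting the constants completes the proof. ∎

This proves part 2 for Gaussian masks. The remaining cases use an immediate consequence of the definition.

**(P)** For each $\varepsilon$ there is $\varepsilon'>0$ such that, if $A'$ is $\varepsilon'$-Gaussian, $\|W^*W-I\|\le\varepsilon'$ and $\|A-A'W\|\le\varepsilon'\sqrt m$, then $A$ is $\varepsilon$-Gaussian.

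### 6.2 Finite-alphabet masks

For $K\ge2$ let $d=u\sqrt v$. Here $u$ is uniform on the $2K$-th roots of unity, and $v$ is independent of $u$ and distributed according to the $K$-point Gauss–Laguerre quadrature rule. The first $2K-1$ moments of $v$ are those of the standard exponential law. So $d$ satisfies the conditions in part 2.

As $K\to\infty$, the law of $d$ converges weakly, and in second moment, to the standard complex Gaussian law. Fix $K$ so large that $d$ can be coupled with a standard complex Gaussian $d'$ with $\mathbb E|d-d'|^2\le\varepsilon'^2/2$.

Couple all mask entries independently in this way, and let $A'$ be the matrix with the Gaussian masks. Since $d-d'$ is subgaussian, Bernstein's inequality gives
$$\|A-A'\|^2/m=\max_j\|d_j-d_j'\|^2/L\le\varepsilon'^2$$
except with probability $ne^{-cL}$. Apply (P) with $W=I$.

### 6.3 Random convolutions

Put $\hat z(t)=\sum_{j=0}^{n-1}z_je^{-2\pi ijt}$. Diagonalizing the convolution gives
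$$(Az)_k=m^{-1/2}\sum_{l=0}^{m-1}g_l\,\hat z(l/m)\,e^{2\pi ikl/m},$$
with independent standard complex Gaussians $g_l$.

For a large integer $K=K(\varepsilon)$, let $L=\lfloor m/(Kn)\rfloor$ and $N=\lfloor m/L\rfloor\le2Kn$. Split the frequencies $l$ into $N$ consecutive blocks of length $L$ and a remainder of length less than $L$. Put $t_j=(j-1)L/m$. Let $\tilde z_l=\hat z(t_j)$ on block $j$, and $\tilde z_l=0$ on the remainder.

Replacing $\hat z(l/m)$ by $\tilde z_l$ turns $Az$ into $A'Wz$. Here $(Wz)_j=\sqrt{L/m}\,\hat z(t_j)$, and $A'$ is the block model in which $U_j$ has entries $L^{-1/2}e^{2\pi ikl/m}$ with $l$ in block $j$.

On block $j$ we have $|\hat z(l/m)-\tilde z_l|^2\le\frac Lm\int_{t_j}^{t_{j+1}}|\hat z'|^2$. On the remainder this quantity is at most $n\|z\|^2$. Also $\int_0^1|\hat z'|^2\le(2\pi n)^2\|z\|^2$. Hence, if weights $\mu_l\ge0$ sum to at most $2L$ on each block and on the remainder,
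$$\frac1m\sum_l\mu_l|\hat z(l/m)-\tilde z_l|^2\le\Big(\frac{8\pi^2}{K^2}+\frac2K\Big)\|z\|^2\le\frac{81}K\|z\|^2 .$$
Taking $\mu_l=1$ and using Parseval's identity gives $\big|\|Wz\|-\|z\|\big|\le9\|z\|/\sqrt K$. The choice $\mu_l=|g_l|^2$ is allowed except with probability $(N+1)e^{-cL}$, and gives $\|A-A'W\|\le9\sqrt{m/K}$.

For $m\ge Cn\log n$, Proposition 8 applies to $A'$. Then (P) proves part 3, and Theorem 2 is complete. ∎

## 7. Pure phase masks have spurious minimizers

Some hypothesis on the masks is needed. Suppose their entries are independent and uniform on the unit circle. Let $x$ be a unit vector with $x_1=0$ and at least two nonzero entries, and let $b=|Ax|$. As $L\to\infty$, the loss $f$ converges almost surely and locally uniformly to
$$\bar f(z)=\tfrac12(\|z\|^2+1)-\mathbb E|a^*x||a^*z|,$$
where $a$ now has independent entries uniform on the unit circle.

For $h\ne0$ we have $\mathbb E|a^*h|^4<2\|h\|^4$. By Hölder's inequality, $\kappa:=\mathbb E|a^*x|$ lies in $(1/\sqrt2,1)$. For small real $\sigma$ and small $h\perp e_1$, expanding and averaging over the first entry of $a$ gives
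$$\bar f\big((\kappa+\sigma)e_1+h\big)=\frac{1-\kappa^2}2+\frac{\sigma^2+\|h\|^2}2-\frac{\mathbb E|a^*x||a^*h|^2}{4\kappa}+O(|\sigma|^3+\|h\|^3).$$
By Cauchy–Schwarz, $\mathbb E|a^*x||a^*h|^2\le\sqrt2\|h\|^2$. Since $\sqrt2<2\kappa$, the quadratic part is positive definite.

So $\kappa e_1$ is a strict local minimizer of $\bar f$ modulo phase, with positive loss. Consequently, almost surely, $f$ has a spurious local minimizer for every sufficiently large number of masks.
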